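\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}
\newcommand\cj{\mathcal{C}}
\newcommand\dual{\mathcal{D}}
\newcommand\Inv{\mathtt{Inv}}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Nm{\operatorname{Nm}}
\newcommand\tn[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\begin{document}
\baselineskip=17pt

\title[Weak mixing of all orders for linear groups]{Weak mixing of all orders for finite and hyperfinite linear groups}
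\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Furstenberg--Zimmer dichotomy holds for actions of arbitrary groups. To count progressions with it, one also has to know that weak mixing implies weak mixing of all orders. For ultraproducts of the groups $\SL_d(\F_q)$ acting on Loeb spaces, this is Tao's problem on mixing for the progressions $x,xg,\dots,xg^k$, which had been solved for at most three terms. We solve it for every $k$ in $\SL_2(\F_q)$, and more generally in $\SL_d(\F_q)$ and $\Sp_d(\F_q)$ for all even $d$, in every characteristic and with a power saving in $q$. For odd $d$ we obtain the same estimate for the shifts $g$ with reducible characteristic polynomial. As a consequence, Szemer\'edi's theorem holds with a power saving in $\SL_d(\F_q)$ for all $d\geq2$ and all lengths.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

\subsection{Motivation}
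Furstenberg's proof \cite{furstenberg} of Szemer\'edi's theorem rests on two facts about measure-preserving $\Z$-actions. First, every such action is a weakly mixing extension of a tower of compact extensions. Second, weak mixing implies weak mixing of all orders, so that the tower determines the statistics of progressions. Jamneshan \cite{jamneshan} proved the first fact for arbitrary groups acting on arbitrary probability algebras. One of his motivations was a structure theory for hyperfinite groups acting on Loeb spaces, which would link ergodic theory to the combinatorics of finite groups. No comparable extension of the second fact is known. Its classical proof uses that the maps $g\mapsto g^i$ are homomorphisms.

The basic test case is an ultraproduct $\Gamma$ of the groups $\SL_d(\F_q)$, with $q\to\infty$, acting on its own Loeb space. These groups are quasirandom in the sense of Gowers \cite{gowers-qr}. Hence the action is weakly mixing (see Bergelson and Tao \cite{bt}), and its Furstenberg--Zimmer tower is trivial. Weak mixing of all orders would say that every dense subset of $\SL_d(\F_q)$ contains, for almost every $g$, as many progressions $x,xg,\dots,xg^k$ as a random set of the same density.

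Gowers \cite{gowers-qr} raised the question of mixing for three-term progressions. Tao \cite{tao} posed the problem for all lengths in $\SL_d(\F_q)$ and solved it for three terms. Gowers' question was then settled for finite simple groups by Peluse \cite{peluse-simple}, and for all quasirandom groups by Bhangale, Harsha and Roy \cite{bhr}. For four terms, Tao obtained a partial result in which $d=2$, the shift $g$ is diagonalizable over $\F_q$, and the error term is not polynomial. We know of no family of groups for which mixing had been established for unrestricted progressions with four or more terms. This paper treats all lengths.

\subsection{Main results}
For an action of a group on a probability space $(X,\mu)$, we denote by $\Inv(X)$ the invariant factor. All actions are measure-preserving.

\begin{theorem}[Hyperfinite weak mixing of all orders]\label{thm-loeb}
Let $d\geq2$ be even and let $q_j\to\infty$ be prime powers. Let $G_j$ be $\SL_d(\F_{q_j})$ or $\Sp_d(\F_{q_j})$, acting on a probability space $X_j$. Let $\Gamma$ and $(X,\mu)$ be the ultraproducts of the $G_j$ and of the $X_j$ along a non-principal ultrafilter, with their Loeb measures. Then for every $k\geq1$ and all $f_0,\dots,f_k\in L^\infty(X)$,
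\[
\int_X\prod_{i=0}^k f_i\circ\gamma^i\,d\mu=\int_X\prod_{i=0}^k\E(f_i|\Inv(X))\,d\mu
\]
for almost every $\gamma\in\Gamma$.
\end{theorem}

We deduce Theorem \ref{thm-loeb} from a quantitative statement about finite groups. A function is \emph{$1$-bounded} if its modulus is at most $1$.

\begin{theorem}[Mixing for progressions]\label{thm-mixing}
Let $d\geq2$ and $k\geq1$, and let $m_0,\dots,m_k$ be distinct integers. There are $C,c>0$ with the following property. Let $G$ be $\SL_d(\F_q)$ or, if $d$ is even, $\Sp_d(\F_q)$. Put $R=G$ if $d$ is even. If $d$ is odd, let $R$ be the set of elements whose characteristic polynomial is reducible over $\F_q$. Then for every action of $G$ on a probability space $(X,\mu)$ and all $1$-bounded measurable $f_0,\dots,f_k$,
\begin{equation}\label{eq-main}
\frac1{|G|}\sum_{g\in R}\left|\int_X\prod_{i=0}^k f_i\circ g^{m_i}\,d\mu-\int_X\prod_{i=0}^k\E(f_i|\Inv(X))\,d\mu\right|\leq Cq^{-c}.
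\end{equation}
\end{theorem}

For even $d$, the action of $G$ on itself gives
\[
\E_{g\in G}\Big|\E_{x\in G}f_0(x)f_1(xg)\cdots f_k(xg^k)-\prod_{i=0}^k\E f_i\Big|\leq Cq^{-c},
\]
which solves Tao's problem for these groups. For odd $d$ we do not solve it completely. The omitted shifts form a proportion at most $1/d$ of the group, and Remark \ref{rem-odd} isolates the missing estimate. The following consequence holds for all $d$.

\begin{corollary}[Szemer\'edi's theorem with a power saving]\label{cor-sz}
For $d\geq2$ and $k\geq1$ there are $C,c>0$ such that every subset of $\SL_d(\F_q)$ of density at least $Cq^{-c}$ contains $k+1$ distinct elements of the form $x,xg,\dots,xg^k$.
\end{corollary}

Behrend's construction \cite{behrend} rules out such a bound in cyclic groups of prime order. Table \ref{tab} compares Theorem \ref{thm-mixing} with the earlier results.

\begin{table}[ht]
\small
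\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Terms}&\textbf{Groups}&\textbf{Shifts}&\textbf{Reference}\\
\hline\hline
$3$&$\SL_d(\F_q)$&all&\cite{tao}\\ \hline
$3$&simple; quasirandom&all&\cite{peluse-simple}; \cite{bhr}\\ \hline
$4$&$\SL_2(\F_q)$&diagonalizable&\cite{tao}\\ \hline
any number&$\SL_d(\F_q)$, $\Sp_d(\F_q)$, $d$ even&all&Theorem \ref{thm-mixing}\\ \hline
any number&$\SL_d(\F_q)$, $d$ odd&reducible&Theorem \ref{thm-mixing}\\ \hline
\end{tabular}
\medskip
\caption{\label{tab}Mixing for the progressions $x,xg,xg^2,\dots$.}
\end{table}

Behind Theorem \ref{thm-mixing} is a structure theorem for Gowers norms along tori. For a finite group $H$, an abelian subgroup $T$, an integer $s\geq1$ and $f\colon H\to\C$, put
\begin{equation}\label{eq-seminorm}
\tn{f}_s\coloneqq\Big(\E_{x,y\in H}\|t\mapsto f(xty)\|_{U^s(T)}^{2^s}\Big)^{1/2^s}.
\end{equation}
This is the Gowers norm of $f$ on a random coset of a random conjugate of $T$. For a normal subgroup $N$ of $H$, let $\E(f|N)$ be the function obtained by averaging $f$ over each coset of $N$.

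\begin{theorem}[Uniformity along tori]\label{thm-uniform}
Let $F=\F_q$, and identify $F^2$ with $K=\F_{q^2}$. Let $(H,T,N)$ be one of the following triples.
\begin{itemize}
\item[(i)] $H=\GL_2(F)$, $T=K^\times$ and $N=\SL_2(F)$.
\item[(ii)] $H=N=\SL_2(F)$, and $T$ is the group of elements of $K$ of norm $1$.
\item[(iii)] $H=B_e(F)$ is the set $F\times F^\times$ with the product $(b,t)(b',t')=(b+t^eb',tt')$, where $e\geq1$, and $T=\{0\}\times F^\times$, $N=F\times\{1\}$.
\end{itemize}
Then for every $s\geq1$ and every $1$-bounded $f\colon H\to\C$,
\[
\tn{f}_s\leq C\big(\|\E(f|N)\|_2+q^{-1}\big)^c,
\]
where $C,c>0$ depend only on $s$ and, in case (iii), on $e$.
\end{theorem}

Thus in $\SL_2(\F_q)$ the analogues of the Host--Kra factors along tori are trivial in every order. Theorem \ref{thm-uniform} is proved in Section \ref{sec-tori}, and the other results in Section \ref{sec-mixing}.

\subsection{Technical innovations}
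A typical progression lies in a coset of a maximal torus, so that progressions are controlled by the seminorms \eqref{eq-seminorm}. The difficulty is to compare the behaviour of a function on different cosets. Tao's argument for four terms does this inside a Borel subgroup. A non-split torus of $\SL_2(\F_q)$ lies in no Borel subgroup, and such tori account for half of the shifts.

The main new tool is a descent, valid in every finite group, which lowers the order $s$ (Proposition \ref{prop-descent}). Suppose that $f$ behaves like a polynomial phase on many cosets of conjugates of $T$. Its ``leading coefficient'' on the coset $xT$ is a function on $H/T$. Since left and right translations commute, this function again has a large seminorm. If this forces it to be constant, the leading coefficients cancel in $f(x)\overline{f(\gamma x)}$, and the order drops. Applying the descent once on each side reduces the problem to functions on the double coset space $T\backslash H/T$.

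For $H=\GL_2(F)$ the double coset space is a copy of $F$. The finite analogue of the hyperbolic law of cosines shows that the curves $t\mapsto xty$ project to the curves $t\mapsto a+\Tr(bt/\bar t)$, where $(a,b)$ ranges over a positive proportion of $F\times K$. The resulting pattern is linear in $(a,b)$, so the additive structure of $F$ becomes available. We treat it in Section \ref{sec-circles} by the degree lowering method of Peluse \cite{peluse-poly} and Peluse and Prendiville \cite{pp}. The use of dual functions in the descent is also inspired by that method. No inverse theorem beyond the one for the $U^2$ norm is needed, which is why all losses are polynomial.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}
Finite sets carry the uniform probability measure, and $\cj$ denotes complex conjugation. Constants may depend on $d,e,k,s$ and the $m_i$, but not on $q$ or on any function.

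For bounded nonnegative quantities $A$ and $B$, we write $A\preceq B$ if $A\leq C(B+q^{-1})^c$ with constants $C\geq1$ and $0<c\leq1$. This relation is transitive. It is unaffected by raising either side to a fixed positive power, and by Jensen's inequality it is preserved under averaging.

To prove $A\preceq B$, it suffices to show that $B\geq\delta^{O(1)}$ whenever $0<\delta\leq1/2$, $A\geq\delta$ and $q\geq\delta^{-C'}$ for a sufficiently large constant $C'$. In such arguments we call a quantity \emph{large} if its modulus is at least $\delta^{O(1)}$, and we call a set large if its density is large.

\subsection{Box norms and Gowers norms}
Let $T$ be a finite abelian group and $n\geq1$. For $h,h'\in T^n$ and $\eps\in\{0,1\}^n$, let $h[\eps]$ have $i$-th coordinate $h_i$ if $\eps_i=0$ and $h'_i$ if $\eps_i=1$. A \emph{cylinder function} on $T^n$ is a product of $1$-bounded functions, each of which is independent of at least one coordinate. For $V\colon T^n\to\C$ and a cylinder function $\beta$, we obtain from $n$ applications of the Cauchy--Schwarz inequality that
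\begin{equation}\label{eq-box}
|\E_hV(h)\beta(h)|^{2^n}\leq\E_{h,h'}\prod_{\eps\in\{0,1\}^n}\cj^{|\eps|}V(h[\eps]).
\end{equation}

Write $h^\omega=h_1^{\omega_1}\cdots h_n^{\omega_n}$ for $\omega\in\{0,1\}^n$. For $\phi\colon T\to\C$ put
\[
\Delta_h\phi(t)\coloneqq\prod_{\omega\in\{0,1\}^n}\cj^{|\omega|}\phi(th^\omega),\qquad
\|\phi\|_{U^n(T)}^{2^n}\coloneqq\E_{t,h}\Delta_h\phi(t).
\]
We use the same notation additively on $F$. The following properties are standard, see \cite[Chapter 11]{tv}. The $U^n$ seminorms increase with $n$ and satisfy the Gowers--Cauchy--Schwarz inequality. They are preserved by pullback under surjective homomorphisms and, for $n\geq2$, by multiplication with characters. One has $\|\phi\|_{U^{n+r}}^{2^{n+r}}=\E_{h\in T^n}\|\Delta_h\phi\|_{U^r}^{2^r}$. If $\phi$ is $1$-bounded, then $|\E\phi\chi|\geq\|\phi\|_{U^2}^2$ for some character $\chi$.

For fixed $t$, only one factor of $\Delta_h\phi(t)$ depends on all coordinates of $h$. Taking this factor for $V$ in \eqref{eq-box}, we get
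\begin{equation}\label{eq-cylinder}
|\E_{t,h}\Delta_h\phi(t)\beta(h)|\leq\|\phi\|_{U^n(T)}
\end{equation}
for every $1$-bounded $\phi$ and every cylinder function $\beta$.

\subsection{The seminorms}
Let $T$ be an abelian subgroup of a finite group $H$. A \emph{random cube} is a tuple $z=(z_\nu)_{\nu\in\{0,1\}^s}$ with $z_\nu=xt^\nu y$, where $x,y\in H$ and $t\in T^s$ are uniform and independent. Its law is invariant under left and right translations by $H$. Put
\[
\langle(f_\nu)\rangle\coloneqq\E_z\prod_{\nu\in\{0,1\}^s}\cj^{|\nu|}f_\nu(z_\nu),
\]
so that $\tn{f}_s^{2^s}=\langle f,\dots,f\rangle$. The Gowers--Cauchy--Schwarz inequality on $T$ and H\"older's inequality give
\begin{equation}\label{eq-gcs}
|\langle(f_\nu)\rangle|\leq\prod_\nu\tn{f_\nu}_s.
\end{equation}
The seminorms $\tn{\cdot}_s$ increase with $s$. They are invariant under left and right translations, under complex conjugation, and under the inversion $x\mapsto x^{-1}$.

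\subsection{Two facts from representation theory}
Every non-trivial irreducible representation of $N=\SL_2(\F_q)$ has dimension at least $(q-1)/2$. By the mixing inequality for quasirandom groups \cite{gowers-qr,bnp}, all $1$-bounded $\phi,\phi'\colon N\to\C$ therefore satisfy
\begin{equation}\label{eq-qr}
\E_{v\in N}\big|\E_{u\in N}\phi(u)\overline{\phi'(vu)}\big|^2\leq|\E\phi|^2+\frac2{q-1}.
\end{equation}

We also use Gluck's character estimate \cite{gluck1,gluck2}. If $G$ is $\SL_d(\F_q)$ or $\Sp_d(\F_q)$, if $\chi$ is a non-trivial irreducible character of $G$, and if $g\in G$ is not central, then
\begin{equation}\label{eq-gluck}
|\chi(g)|\leq O(q^{-1/2})\,\chi(1).
\end{equation}

\section{Dual functions and double cosets}\label{sec-descent}

In this section, $H$ is an arbitrary finite group, $T$ is an abelian subgroup and $L$ is any subgroup. The number $q$ enters only through the relation $\preceq$.

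\begin{proposition}[Descent]\label{prop-descent}
Let $s\geq1$. Suppose that
\begin{equation}\label{eq-hyp}
\tn{W}_s\preceq|\E W|
\end{equation}
for all $1$-bounded $W\colon H\to\C$ which are left $L$-invariant and right $T$-invariant. Let $f\colon H\to\C$ be $1$-bounded and left $L$-invariant, and put $\partial_\gamma f(x)\coloneqq f(x)\overline{f(\gamma x)}$.
\begin{itemize}
\item[(i)] If $s=1$, then $\tn{f}_1\preceq|\E f|$.
\item[(ii)] If $s\geq2$, then $\tn{f}_s\preceq\E_{\gamma\in H}\tn{\partial_\gamma f}_{s-1}$.
\end{itemize}
The constants depend only on $s$ and on the constants in \eqref{eq-hyp}.
\end{proposition}

The proof consists of three inequalities. For $\phi\colon H\to\C$, define the \emph{dual function along $T$} by
\[
\dual\phi(x)\coloneqq\E_{t\in T^s}\prod_{\nu\in\{0,1\}^s\setminus\{0\}}\cj^{|\nu|}\phi(xt^\nu).
\]
We write $f^y(x)\coloneqq f(xy)$.

\begin{lemma}\label{lem-d1}
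If $f$ is $1$-bounded, then $\tn{f}_s^{2^{s+1}}\leq\E_{y\in H}\tn{\dual f^y}_s$.
\end{lemma}

\begin{proof}
Put $D_y(x)=\dual f^y(xy^{-1})$ and $D=\E_yD_y$. For every $\psi\colon H\to\C$,
\[
\E_x\psi(x)D(x)=\E_{x,y}\psi(xy)\dual f^y(x)=\langle\psi,f,\dots,f\rangle,
\]
where $\psi$ occupies the vertex $\nu=0$. Take first $\psi=f$ and then $\psi=\overline{D_y}$. The Cauchy--Schwarz inequality and \eqref{eq-gcs} give
\[
\tn{f}_s^{2^{s+1}}\leq\E_x|D(x)|^2=\E_y\langle\overline{D_y},f,\dots,f\rangle\leq\E_y\tn{D_y}_s.
\]
Finally, $D_y$ is a right translate of $\dual f^y$.
\end{proof}

For the next two lemmas, let $s\geq2$ and $n=s-1$, and let $\phi\colon H\to\C$ be $1$-bounded. For $h,h'\in T^n$ define
\begin{equation}\label{eq-W}
w_h(x)\coloneqq\E_{t\in T}\prod_{\omega\in\{0,1\}^n}\cj^{|\omega|}\phi(xth^\omega),\qquad
W_{h,h'}\coloneqq\prod_{\eps\in\{0,1\}^n}\cj^{|\eps|}w_{h[\eps]}.
\end{equation}
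These functions are $1$-bounded and right $T$-invariant. They are left $L$-invariant if $\phi$ is.

\begin{lemma}\label{lem-d2}
We have $\tn{\dual\phi}_s^{2^{s+n}}\leq\E_{h,h'}\tn{W_{h,h'}}_s$.
\end{lemma}

\begin{proof}
Averaging over the last coordinate of $t$ in the definition of $\dual\phi$ gives
\[
\dual\phi(x)=\E_{h\in T^n}\overline{w_h(x)}\prod_{\omega\in\{0,1\}^n\setminus\{0\}}\cj^{|\omega|}\phi(xh^\omega).
\]
Insert this at every vertex $z_\nu$ of a random cube. We write the averaging variable at the vertex $\nu$ as $hr_\nu$, with $h$ and all $r_\nu$ uniform and independent in $T^n$. For fixed $h$, translate the cube on the right by $(h_1\cdots h_n)^{-1}$. This preserves the law of the cube and the values of the functions $w_{hr_\nu}$. Hence
\[
\tn{\dual\phi}_s^{2^s}=\E_{z,r}\E_h\,\beta_{z,r}(h)\prod_\nu\cj^{|\nu|+1}w_{hr_\nu}(z_\nu),
\]
where
\[
\beta_{z,r}(h)=\prod_\nu\prod_{\omega\neq0}\cj^{|\nu|+|\omega|}\phi\big(z_\nu(h_1\cdots h_n)^{-1}h^\omega r_\nu^\omega\big).
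\]
The factor indexed by $(\nu,\omega)$ is independent of $h_i$ whenever $\omega_i=1$. Thus $\beta_{z,r}$ is a cylinder function. By H\"older's inequality and \eqref{eq-box},
\[
\tn{\dual\phi}_s^{2^{s+n}}\leq\E_r\E_{h,h'}\E_z\prod_\nu\cj^{|\nu|+1}W_{hr_\nu,h'r_\nu}(z_\nu).
\]
By \eqref{eq-gcs}, the average over $z$ has modulus at most $\tn{W_{hr_0,h'r_0}}_s$. The pair $(hr_0,h'r_0)$ is uniformly distributed, and the claim follows.
\end{proof}

\begin{lemma}\label{lem-d3}
We have
\[
\E_{h,h'}|\E W_{h,h'}|^2\leq\E_{x,x'\in H}\big\|t\mapsto\phi(xt)\overline{\phi(x't)}\big\|_{U^n(T)}.
\]
\end{lemma}

\begin{proof}
Put $V_{x,x'}(h)=w_h(x)\overline{w_h(x')}$. The left-hand side equals
\[
\E_{x,x'}\E_{h'}\E_hV_{x,x'}(h)\prod_{\eps\neq0}\cj^{|\eps|}V_{x,x'}(h[\eps]).
\]
For fixed $x,x',h'$, the product over $\eps\neq0$ is a cylinder function of $h$. Moreover,
\[
V_{x,x'}(h)=\E_{u,t\in T}\Delta_h\psi_u(t),\qquad\text{where }\psi_u(t)=\phi(xt)\overline{\phi(x'ut)}.
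\]
By \eqref{eq-cylinder}, the average over $h$ has modulus at most $\E_u\|\psi_u\|_{U^n(T)}$. It remains to absorb $u$ into $x'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-descent}]
Each $f^y$ is left $L$-invariant. If $s=1$, then $\dual f^y(x)=\E_t\overline{f^y(xt)}$ is also right $T$-invariant and has mean $\overline{\E f}$. So (i) follows from Lemma \ref{lem-d1} and \eqref{eq-hyp}.

Let $s\geq2$, and let $W^y_{h,h'}$ be the functions \eqref{eq-W} for $\phi=f^y$. Lemmas \ref{lem-d1} and \ref{lem-d2}, the hypothesis \eqref{eq-hyp}, and Lemma \ref{lem-d3} give in turn
\begin{align*}
\tn{f}_s&\preceq\E_y\E_{h,h'}\tn{W^y_{h,h'}}_s\preceq\E_y\E_{h,h'}|\E W^y_{h,h'}|^2\\
&\leq\E_{x,x',y}\big\|t\mapsto f(xty)\overline{f(x'ty)}\big\|_{U^{s-1}(T)}.
\end{align*}
Substitute $x'=\gamma x$. By H\"older's inequality, the last expression is at most $\E_\gamma\tn{\partial_\gamma f}_{s-1}$.
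\end{proof}

\begin{remark}
If $\phi$ is a polynomial phase of degree $n$ on $xT$, then $h\mapsto w_h(x)$ is its top-order multilinear form. For $n=1$ this is the eigenvalue of an eigenfunction relative to the $T$-invariant factor. Lemma \ref{lem-d2} transfers structure from $\dual\phi$ to these relative eigenvalues, without any description of $\phi$ on the individual cosets.
\end{remark}

\section{Lines and circles over a finite field}\label{sec-circles}

In this section, we prove the estimate which will verify the hypothesis \eqref{eq-hyp}. Let $K$ be either $F=\F_q$ or its quadratic extension, and let $\Tr\colon K\to F$ be the trace. Let $S$ be a subgroup of $K^\times$ with $|S|\geq(q-1)/e$.

\begin{proposition}\label{prop-circles}
For every $s\geq1$ and every $1$-bounded $W\colon F\to\C$,
\[
\E_{a\in F,\,b\in K}\big\|t\mapsto W(a+\Tr(bt))\big\|_{U^s(S)}^{2^s}\preceq|\E W|.
\]
\end{proposition}

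For $y=(b,t)\in K\times S^s$ and $\nu\in\{0,1\}^s$, put $P_\nu(y)=\Tr(bt^\nu)$. For a tuple $\mathbf f=(f_\nu)$ of $1$-bounded functions on $F$, put
\[
\Lambda(\mathbf f)\coloneqq\E_{a\in F}\E_y\prod_\nu f_\nu(a+P_\nu(y)).
\]
The left-hand side in Proposition \ref{prop-circles} is $\Lambda(\mathbf f)$ with $f_\nu=\cj^{|\nu|}W$. In this section, characters are additive characters of $F$.

\begin{lemma}\label{lem-control}
\begin{itemize}
\item[(i)] For every $\kappa\in\{0,1\}^s$, we have $|\Lambda(\mathbf f)|\leq\|f_\kappa\|_{U^{2^s}(F)}+O(1/q)$.
\item[(ii)] If all $f_\nu$ are characters and one of them is non-trivial, then $\Lambda(\mathbf f)=O(1/q)$.
\end{itemize}
\end{lemma}

\begin{proof}
For all but a proportion $4^s/|S|$ of the $t\in S^s$, the elements $t^\nu$ are distinct. Fix such a $t$. The linear forms $\ell_\nu(a,b)=a+\Tr(bt^\nu)$ on the $F$-vector space $F\times K$ are pairwise non-proportional. For $\nu\neq\kappa$, choose a vector $v_\nu$ with $\ell_\nu(v_\nu)=0$ and $\ell_\kappa(v_\nu)=1$. Translate $(a,b)$ by $\sum_{\nu\neq\kappa}h_\nu v_\nu$, and average over the $h_\nu\in F$. The factors with $\nu\neq\kappa$ form a cylinder function of $h$. So \eqref{eq-box} bounds the average by $\|f_\kappa\|_{U^{2^s-1}}$, which proves (i).

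For (ii), write $f_\nu(a)=\psi(\alpha_\nu a)$ with $\alpha_\nu\in F$ and a fixed non-trivial character $\psi$. The average over $b$ vanishes unless $\sum_\nu\alpha_\nu t^\nu=0$. This is a nonzero polynomial in $t$ of degree at most $s$. By the Schwartz--Zippel lemma, it vanishes on a proportion at most $s/|S|$ of $S^s$.
\end{proof}

Proposition \ref{prop-circles} follows from the case $J=\{0,1\}^s$ of the next lemma. The proof is the degree lowering argument of \cite{peluse-poly,pp}. We give it in full, since we need it for the present pattern and in every characteristic.

\begin{lemma}\label{lem-lowering}
Let $J\subset\{0,1\}^s$ be non-empty, and suppose that $f_\nu$ is a character for all $\nu\notin J$. Let $0<\delta\leq1/2$. Suppose that $|\Lambda(\mathbf f)|\geq\delta$ and that $q\geq\delta^{-C'}$ for a sufficiently large constant $C'$. Then $f_\nu=1$ for $\nu\notin J$, and $\E f_\nu$ is large for $\nu\in J$.
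\end{lemma}

\begin{proof}
We use induction on $|J|$. Fix $\kappa\in J$ and put
\[
\Phi_y(a)=\prod_{\nu\neq\kappa}f_\nu\big(a+P_\nu(y)-P_\kappa(y)\big),\qquad D=\E_y\Phi_y.
\]
If $f_\kappa$ is replaced by a function $\phi$, then the value of $\Lambda$ is $\E\phi D$.

Suppose that $J=\{\kappa\}$, and let $\chi=\prod_{\nu\neq\kappa}\overline{f_\nu}$. Then $D=\lambda\overline\chi$, where $\lambda$ is the value of $\Lambda$ with $\chi$ in place of $f_\kappa$. As $|\lambda|\geq\delta$, Lemma \ref{lem-control}(ii) shows that all these characters are trivial. Hence $|\E f_\kappa|\geq\delta$.

Now let $|J|\geq2$. By the Cauchy--Schwarz inequality, $\E\overline DD\geq\delta^2$. Lemma \ref{lem-control}(i), with $\overline D$ in place of $f_\kappa$, shows that $\|D\|_{U^{2^s}}$ is large. We claim that for $1\leq n\leq2^s-2$,
\begin{equation}\label{eq-lower}
\|D\|_{U^{n+2}}\text{ is large}\quad\Longrightarrow\quad\|D\|_{U^{n+1}}\text{ is large}.
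\end{equation}

Assume that $\|D\|_{U^{n+2}}$ is large. Then there are a large set $\Omega\subset F^n$ and characters $\chi_h$ such that $\E\chi_h\Delta_hD$ is large for $h\in\Omega$. For such $h$, let $\psi_h$ be the multiple of $\chi_h$ by a constant of modulus $1$ for which $\E\psi_h\Delta_hD>0$. For $h\notin\Omega$, put $\chi_h=1$ and $\psi_h=0$. Then $\E_{a,h}\psi_h(a)\Delta_hD(a)$ is large.

In $\Delta_hD(a)$, expand the factor $\cj^nD(a+\Sigma h)$ as an average over $y$, where $\Sigma h=h_1+\dots+h_n$. The remaining factors form a cylinder function of $h$. We apply \eqref{eq-box} for fixed $a$ and $y$, and conclude that
\[
\E_{h,h'}\E_{a,y}\prod_{\eps\in\{0,1\}^n}\cj^{|\eps|}\Big(\psi_{h[\eps]}(a)\,\cj^n\Phi_y(a+\Sigma h[\eps])\Big)
\]
is large. The inner average is $\Lambda(\mathbf f')$, where
\[
f'_\kappa=\prod_\eps\cj^{|\eps|}\psi_{h[\eps]},\qquad f'_\nu(a)=\prod_\eps\cj^{n+|\eps|}f_\nu(a+\Sigma h[\eps])\quad(\nu\neq\kappa).
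\]
For $\nu\notin J$, the function $f'_\nu$ is a constant of modulus $1$. The function $f'_\kappa$ vanishes unless all $h[\eps]$ lie in $\Omega$, and in that case it is a character times a constant of modulus $1$. We can therefore apply the induction hypothesis for $J\setminus\{\kappa\}$. It shows that for a large set of pairs $(h,h')$ we have $h\in\Omega$ and $\prod_\eps\cj^{|\eps|}\chi_{h[\eps]}=1$.

Fix $h'$ for which this holds for a large set of $h$, and put $\chi'_h=\prod_{\eps\neq0}\cj^{|\eps|+1}\chi_{h[\eps]}$. Then $\chi'_h=\chi_h$ on a large subset of $\Omega$. Moreover, $h\mapsto\chi'_h(u)$ is a cylinder function for every $u\in F$. By \eqref{eq-cylinder},
\begin{align*}
\E_h|\E\chi'_h\Delta_hD|^2&=\E_u\E_{a,h}\Delta_h(\Delta_uD)(a)\overline{\chi'_h(u)}\\
&\leq\E_u\|\Delta_uD\|_{U^n}\leq\|D\|_{U^{n+1}}^2.
\end{align*}
The left-hand side is large, which proves \eqref{eq-lower}.

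By iterating \eqref{eq-lower}, we see that $\|D\|_{U^2}$ is large. Hence $\Lambda$ remains large when $f_\kappa$ is replaced by a suitable character. By the induction hypothesis, $f_\nu=1$ for $\nu\notin J$, and $\E f_\nu$ is large for $\nu\in J\setminus\{\kappa\}$. A second choice of $\kappa\in J$ completes the proof.
\end{proof}

\section{Uniformity along tori}\label{sec-tori}

We now prove Theorem \ref{thm-uniform}, which asserts that $\tn{f}_s\preceq\|\E(f|N)\|_2$.

\subsection{Non-split tori}
Let $(H,T,N)$ be as in Theorem \ref{thm-uniform}(i). For $z\in K$, write $\bar z=z^q$ and $\Nm z=z\bar z$, and let $S$ be the group of elements of norm $1$. The homomorphism $t\mapsto t/\bar t$ maps $K^\times$ onto $S$. Every $F$-linear map $x\colon K\to K$ has a unique expression
\[
x(z)=\alpha z+\beta\bar z\qquad(\alpha,\beta\in K),
\]
and $\det x=\Nm\alpha-\Nm\beta$. For $x\in H$ put
\[
\sigma(x)\coloneqq\Nm\alpha/\det x\in F.
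\]
This is a form of the distance function on the finite upper half-plane, see \cite{terras}.

\begin{lemma}\label{lem-double}
If $W\colon H\to\C$ is $1$-bounded and both left and right $T$-invariant, then $\tn{W}_s\preceq|\E W|$ for every $s\geq1$.
\end{lemma}

\begin{proof}
For $t,t'\in T$, the map $txt'$ has coefficients $(tt'\alpha,t\bar t'\beta)$. If $\alpha\beta\neq0$, the double coset of $x$ is therefore determined by $\Nm(\beta/\alpha)=1-1/\sigma(x)$. The conditions $\alpha=0$ and $\beta=0$ each define one double coset, on which $\sigma=0$ and $\sigma=1$ respectively. Thus $W=W_0\circ\sigma$ with a $1$-bounded function $W_0\colon F\to\C$.

Counting coefficients shows that $\sigma$ takes each of the values $0,1$ with probability $1/(q^2-q)$, and every other value with probability $(q+1)/(q^2-q)\leq3/q$. In particular, $\E W=\E W_0+O(1/q)$.

Let $x,y\in H$ have coefficients $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$, and put $\sigma_1=\sigma(x)$, $\sigma_2=\sigma(y)$. The coefficient of $z$ in $xty$ is $\alpha_1\alpha_2t+\beta_1\bar\beta_2\bar t$. Take its norm and divide by $\det(xty)=\Nm t\det x\det y$. This gives
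\begin{equation}\label{eq-cosine}
\sigma(xty)=a+\Tr(bt/\bar t),
\end{equation}
where
\[
a=\sigma_1\sigma_2+(\sigma_1-1)(\sigma_2-1),\qquad b=\frac{\alpha_1\alpha_2\bar\beta_1\beta_2}{\det x\det y}.
\]

We bound the distribution of $(a,b)$. With $u=\sigma_1\sigma_2$ and $v=(\sigma_1-1)(\sigma_2-1)$, we have $a=u+v$ and $\Nm b=uv$. So $(a,b)$ determines $(u,v)$ up to order. In turn, $(u,v)$ determines the sum and the product of $\sigma_1$ and $\sigma_2$. Hence a given $(a,b)$ arises from at most four pairs $(\sigma_1,\sigma_2)$. Replacing $x$ by $xt$ multiplies $b$ by $t/\bar t$. Conditionally on $(\sigma_1,\sigma_2)$, the element $b$ is therefore uniformly distributed among the elements of norm $uv$.

It follows that each pair $(a,b)\in F\times K$ with $b\neq0$ has probability at most $36/q^3$. The event $b=0$ has probability $O(q^{-2})$. Since Gowers norms are nonnegative, \eqref{eq-cosine} yields
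\[
\tn{W}_s^{2^s}\leq36\,\E_{a\in F,\,b\in K}\big\|t\mapsto W_0(a+\Tr(bt))\big\|_{U^s(S)}^{2^s}+O(q^{-2}).
\]
Now apply Proposition \ref{prop-circles}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uniform}(i)]
For $1$-bounded $f$, the inequality \eqref{eq-qr} gives
\begin{equation}\label{eq-relative}
\begin{aligned}
\E_\gamma\|\E(\partial_\gamma f|N)\|_2^2&=\E_{\gamma,x\in H}\E_{v\in N}\big|\E_{u\in N}f(ux)\overline{f(\gamma vux)}\big|^2\\
&\leq\|\E(f|N)\|_2^2+\frac2{q-1}.
\end{aligned}
\end{equation}
We use induction on $s$. Suppose that \eqref{eq-hyp} holds for the order $s$ and some subgroup $L$. Then
\begin{equation}\label{eq-step}
\tn{f}_s\preceq\|\E(f|N)\|_2\quad\text{for all $1$-bounded left $L$-invariant $f$.}
\end{equation}
For $s=1$ this follows from Proposition \ref{prop-descent}(i). For $s\geq2$ it follows from Proposition \ref{prop-descent}(ii), the induction hypothesis applied to the functions $\partial_\gamma f$, and \eqref{eq-relative}.

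By Lemma \ref{lem-double}, we may take $L=T$. Since $TN=H$, the function $\E(f|N)$ is constant when $f$ is left $T$-invariant. So \eqref{eq-step} says that $\tn{f}_s\preceq|\E f|$ for such $f$. By invariance under inversion, the same holds for right $T$-invariant functions. This is \eqref{eq-hyp} for $L=\{1\}$, and a second application of \eqref{eq-step} closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uniform}(ii)]
We may assume that $s\geq2$. By splitting $f$ into its even and odd parts, we may also assume that $f(-x)=\chi(-1)f(x)$ for a character $\chi$ of $F^\times$. The subgroup $H_0=F^\times\SL_2(F)$ has index at most $2$ in $\GL_2(F)$, and $H_0\cap K^\times=F^\times S$. Define $\tilde f(\lambda x)=\chi(\lambda)f(x)$ for $\lambda\in F^\times$ and $x\in\SL_2(F)$, and let $\tilde f=0$ outside $H_0$. Then $|\E(\tilde f|\SL_2(F))|\leq|\E f|$ everywhere.

Let $x,y\in\SL_2(F)$. The function $t\mapsto\tilde f(xty)$ on $K^\times$ is supported on $F^\times S$. Its pullback to $F^\times\times S$ is the product of $\chi$ and $t\mapsto f(xty)$. Hence
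\[
\|t\mapsto\tilde f(xty)\|_{U^s(K^\times)}^{2^s}\geq2^{-s-1}\|t\mapsto f(xty)\|_{U^s(S)}^{2^s}.
\]
The left-hand side is unchanged if $x$ and $y$ are multiplied by scalars. Therefore $\tn{\tilde f}_s^{2^s}\geq2^{-s-3}\tn{f}_s^{2^s}$, and the claim follows from part (i).
\end{proof}

\begin{remark}
Quasirandomness alone does not imply Theorem \ref{thm-uniform}(ii). Replace $T$ by the upper unipotent subgroup, and let $f(x)=\psi(x_{21})$ for a non-trivial additive character $\psi$. Then $\E f=O(1/q)$, but $\tn{f}_2=1$. This function is invariant under $T$ on both sides, so it is Lemma \ref{lem-double} that fails.
\end{remark}

\subsection{Split tori}
In the solvable group $B_e(F)$ the inequality \eqref{eq-relative} fails, because the functions on $H$ form a relatively compact extension of the functions on $H/N$. The descent leads to eigenfunctions of $N$, which we treat directly.

\begin{proof}[Proof of Theorem \ref{thm-uniform}(iii)]
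A right $T$-invariant function on $H$ depends only on the first coordinate. For $x=(a,r)$ and $y=(b,r')$, the first coordinate of $x(0,t)y$ is $a+r^ebt^e$. Proposition \ref{prop-circles}, with $K=F$ and $S$ the group of $e$-th powers, thus gives \eqref{eq-hyp} for $L=\{1\}$ and all $s$. By Proposition \ref{prop-descent}(i), this settles the case $s=1$. Let $s\geq2$, and assume the result for $s-1$.

By an \emph{eigenfunction} we mean a $1$-bounded $\phi\colon H\to\C$ such that $\phi(xu)=\lambda(u)\phi(x)$ for all $x\in H$ and $u\in N$, where $\lambda$ is a character of $N\cong F$. A $1$-bounded $f$ is the orthogonal sum of the eigenfunctions $f_\lambda(x)=\E_{u\in N}f(xu)\overline{\lambda(u)}$. Proposition \ref{prop-descent}(ii) and the induction hypothesis give
\begin{equation}\label{eq-eigen}
\tn{f}_s\preceq\E_{x,x'}\big|\E_{u\in N}f(xu)\overline{f(x'u)}\big|^2=\sum_\lambda\|f_\lambda\|_2^4\leq\max_\lambda\E f\overline{f_\lambda}.
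\end{equation}

Next let $\phi$ be an eigenfunction with $\lambda\neq1$. In the random cube $(xt^\nu y)_\nu$, replace $x$ by $x(b,1)$ with $b\in F$ uniform. If $r$ is the second coordinate of $y$, this multiplies $\prod_\nu\cj^{|\nu|}\phi(xt^\nu y)$ by
\[
\lambda\Big(br^{-e}\prod_{i=1}^s(1-t_i^{-e})\Big).
\]
The average over $b$ vanishes unless $t_i^e=1$ for some $i$. Hence
\begin{equation}\label{eq-nontrivial}
\tn{\phi}_s^{2^s}\leq\frac{se}{q-1}.
\end{equation}

Suppose now that the $f_\nu$ are $1$-bounded and that $\langle(f_\nu)\rangle$ is large. Fix a vertex $\kappa$. Conditioning on $z_\kappa$, we can write $\langle(f_\nu)\rangle=\E(D\,\cj^{|\kappa|}f_\kappa)$, where $D$ is $1$-bounded and does not depend on $f_\kappa$. Then $\E D\overline D$ is large, and so is $\tn{D}_s$ by \eqref{eq-gcs}. By \eqref{eq-eigen} applied to $D$, the value $\langle(f_\nu)\rangle$ remains large when $f_\kappa$ is replaced by a suitable eigenfunction. By \eqref{eq-gcs} and \eqref{eq-nontrivial}, this eigenfunction is $N$-invariant.

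Finally, let $\tn{f}_s$ be large. Starting from $\langle f,\dots,f\rangle$, make this replacement successively at all vertices $\kappa\neq0$. We obtain $1$-bounded $N$-invariant functions $\phi_\kappa$ such that $\langle f,(\phi_\kappa)_{\kappa\neq0}\rangle$ is large. Translating the random cube on the right by a uniform element of $N$ replaces $f$ by $\E(f|N)$ in this expression. Hence $\|\E(f|N)\|_2$ is large.
\end{proof}

\section{Multiple mixing}\label{sec-mixing}

Let $G$ and $R$ be as in Theorem \ref{thm-mixing}, and put $F=\F_q$ and $V=F^d$. Call $g\in G$ \emph{regular} if its characteristic polynomial has no repeated root. The other elements lie in a proper subvariety of bounded degree, so their proportion is $O(1/q)$. The centralizer of a regular element is the group of $F$-points of a maximal torus. These groups are abelian and fall into $O(1)$ conjugacy classes, see \cite[\S3.3]{carter}.

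\begin{lemma}\label{lem-embed}
Let $g\in R$ be regular, with centralizer $Z$ in $G$. There are a finite extension $F'$ of $F$, a triple $(H,T,N)$ over $F'$ as in Theorem \ref{thm-uniform}(ii) or (iii), with $e\in\{2,d\}$, and a homomorphism $\iota\colon H\to G$ such that $\iota(T)\subset Z$ and $\iota$ is injective on $N$.
\end{lemma}

\begin{proof}
First let $G=\SL_d(F)$. If the characteristic polynomial is reducible, then $V=V_1\oplus V_2$ with $g$-invariant subspaces of dimensions $d_1,d_2\geq1$. Fix a nonzero linear map $M\colon V\to V_1$ which vanishes on $V_1$. The formula
\[
\iota(b,t)=(1+bM)\big(t^{d_2}\mathrm{id}_{V_1}\oplus t^{-d_1}\mathrm{id}_{V_2}\big)
\]
defines the required homomorphism on $B_d(F)$.

If the characteristic polynomial is irreducible, then $d$ is even. Identify $V$ with the field $F[g]$, and let $F'$ be its subfield of index $2$. The group $\SL_2(F')$ of $F'$-linear maps of determinant $1$ lies in $G$. Its subgroup $T$ consists of multiplications by elements of $F[g]$, so it commutes with $g$.

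Now let $G=\Sp_d(F)$, with symplectic form $[\cdot,\cdot]$. The algebra $F[g]$ is a product of fields, and $V$ is a free module of rank one over it. The adjoint $a\mapsto a^*$ is an involution of $F[g]$ with $g^*=g^{-1}$. Let $A$ be a minimal nonzero ideal preserved by it. Then $V_1=AV$ is non-degenerate. The involution is non-trivial on $A$. Otherwise $g=\pm1$ on $V_1$, and regularity would force $\dim V_1=1$. Hence the fixed elements of $A$ form a field $F'$, and $A$ is either its quadratic extension or $F'\times F'$.

The restriction of $[\cdot,\cdot]$ to $V_1$ is the trace of an $F'$-bilinear form. That form is alternating, because every element of $F'$ can be written as $a+a^*$ with $a\in A$, and $[(a+a^*)v,v]=0$. Since $\dim_{F'}V_1=2$, we obtain an embedding of $\SL_2(F')$ in $G$ which acts trivially on $V_1^\perp$. The group $\{a\in A:aa^*=1\}$ lies in this $\SL_2(F')$ and commutes with $g$. If $A$ is a field, this group is the torus in Theorem \ref{thm-uniform}(ii). Otherwise it is the diagonal torus in a suitable basis, and we use the upper triangular subgroup, which is isomorphic to $B_2(F')$.
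\end{proof}

The next lemma is a standard generalized von Neumann inequality.

\begin{lemma}\label{lem-vn}
Let a finite cyclic group $T$ act on $(X,\mu)$. Let $m_0=0$, let $m_1,\dots,m_k$ be nonzero integers, and let $\phi_0,\dots,\phi_k$ be $1$-bounded. Then
\[
\E_{t\in T}\Big|\int_X\prod_{i=0}^k\phi_i(t^{m_i}x)\,d\mu(x)\Big|\leq O(1)\int_X\|t\mapsto\phi_0(tx)\|_{U^{k+1}(T)}\,d\mu(x).
\]
\end{lemma}

\begin{proof}
Remove the absolute value by inserting a factor $\theta(t)$ of modulus $1$. Substitute $t=t_1\cdots t_k$, replace $x$ by $t_0t_1^{-m_1}\cdots t_k^{-m_k}x$, and average over $t_0,\dots,t_k\in T$. The factor $\theta$ is independent of $t_0$. For $i\geq1$, the factor containing $\phi_i$ is independent of $t_i$. Fix $x$ and put $\psi(t)=\phi_0(tx)$. By \eqref{eq-box}, the modulus of the average over $t_0,\dots,t_k$, raised to the power $2^{k+1}$, is at most
\[
\E_{h\in T^k}\big|\E_t\Delta_{(h_1^{m_1},\dots,h_k^{m_k})}\psi(t)\big|^2\leq|m_1\cdots m_k|\,\|\psi\|_{U^{k+1}(T)}^{2^{k+1}}.
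\]
Here we used that the $m_i$-th powers have index at most $|m_i|$ in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mixing}]
The difference in \eqref{eq-main} telescopes into $k+1$ integrals, each containing a function $f_i-\E(f_i|\Inv(X))$. We may rescale this function, relabel, and subtract a common integer from the $m_i$. It therefore suffices to show the following. If $m_0=0$ and $\E(f_0|\Inv(X))=0$, then
\[
\Phi(g)\coloneqq\Big|\int_X\prod_{i=0}^kf_i\circ g^{m_i}\,d\mu\Big|
\]
satisfies $\E_g1_R(g)\Phi(g)\preceq0$.

We may restrict to the regular $g\in R$ whose centralizer is conjugate to a fixed group $Z$. Choose $(H,T,N)$ and $\iota$ for $Z$ by Lemma \ref{lem-embed}, and note that $T$ is cyclic. Each of these $g$ has at least $|Z|$ representations $g=yzy^{-1}$ with $y\in G$ and $z\in Z$. Their total contribution is thus at most
\[
I\coloneqq\E_{y\in G,\,z\in Z}\Phi(yzy^{-1})=\E_{y,z}\E_{t\in T}\Phi(yz\iota(t)y^{-1}).
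\]
For fixed $y$ and $z$, apply Lemma \ref{lem-vn} to the action $t\mapsto y\iota(t)y^{-1}$ and the functions $\phi_i=f_i\circ(yzy^{-1})^{m_i}$. After the substitution $x\mapsto yx$, we get
\[
I\leq O(1)\,\E_y\int_X\|t\mapsto f_0(y\iota(t)x)\|_{U^{k+1}(T)}\,d\mu(x).
\]

Define $\psi_{y,x}\colon H\to\C$ by $\psi_{y,x}(\eta)=f_0(y\iota(\eta)x)$. Replace $y$ by $y\iota(\eta)$ and $x$ by $\iota(\eta')x$, and average over $\eta,\eta'\in H$. H\"older's inequality and Theorem \ref{thm-uniform}, over the field $F'$ of order at least $q$, give
\[
I\preceq\E_y\int_X\tn{\psi_{y,x}}_{k+1}\,d\mu(x)\preceq\E_y\int_X\|\E(\psi_{y,x}|N)\|_2^2\,d\mu(x).
\]
Expanding the square shows that the last expression equals
\begin{equation}\label{eq-last}
\E_{u\in N}\E_{y\in G}\int_X\big(f_0\circ y\iota(u)y^{-1}\big)\,\overline{f_0}\,d\mu.
\end{equation}

By Schur's lemma, the average over the conjugates of $\iota(u)$ acts on each isotypic component of $L^2(X)$ by a scalar. Its modulus is $|\chi(\iota(u))|/\chi(1)$, where $\chi$ is the corresponding character. The trivial component of $f_0$ vanishes. The centre of $G$ has at most $d$ elements, $|N|\geq q$, and $\iota$ is injective on $N$. So $\iota(u)$ is central for a proportion $O(1/q)$ of the $u\in N$. By \eqref{eq-gluck}, the quantity \eqref{eq-last} is $O(q^{-1/2})$. Hence $I\preceq0$.
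\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sz}]
The elements of $G=\SL_d(\F_q)$ with irreducible characteristic polynomial lie in the conjugates of one torus. This torus has index at least $d$ in its normalizer, so $R$ has density at least $1-1/d$. The elements with $g^i=1$ for some $1\leq i\leq k$ lie in a proper subvariety, and have density $O(1/q)$.

Let $A\subset G$ have density $\alpha$. Apply Theorem \ref{thm-mixing} to the action $g\cdot x=xg^{-1}$, with $m_i=-i$ and $f_i=1_A$. If $A$ contains no progression with $k+1$ distinct terms, then the summand in \eqref{eq-main} equals $\alpha^{k+1}$ for a proportion at least $1/2-O(1/q)$ of the $g\in G$. Hence $\alpha^{k+1}=O(q^{-c})$.
\end{proof}

\begin{remark}\label{rem-odd}
Let $d$ be odd, $H=\SL_d(\F_q)$, and let $T$ be the group of elements of norm $1$ in $\F_{q^d}$. Suppose that Lemma \ref{lem-double} holds for this pair. The proof of Theorem \ref{thm-uniform}(i) then applies with $N=H$, and gives Theorem \ref{thm-mixing} with $R=G$. We have not been able to prove that lemma. For $d\geq3$ we know of no substitute for the linear structure in \eqref{eq-cosine}.
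\end{remark}

It remains to pass to the ultraproduct.

\begin{proof}[Proof of Theorem \ref{thm-loeb}]
We may assume that the $f_i$ are $1$-bounded. Each $f_i$ agrees almost everywhere with the ultralimit of $1$-bounded measurable functions $f_{i,j}$ on $X_j$. Let $\tilde f_i$ be the ultralimit of the functions $\tilde f_{i,j}=\E(f_{i,j}|\Inv(X_j))$. It is $\Gamma$-invariant.

We check that $\tilde f_i=\E(f_i|\Inv(X))$. Let $v\in L^\infty(X)$ be $\Gamma$-invariant, and write it as an ultralimit of uniformly bounded functions $v_j$. The integral $\int((f_i-\tilde f_i)\circ\gamma)\,v\,d\mu$ does not depend on $\gamma$. Its Loeb average over $\gamma$ is the ultralimit of
\[
\int_{X_j}\E_{g\in G_j}\big((f_{i,j}-\tilde f_{i,j})\circ g\big)\,v_j=0.
\]
So $f_i-\tilde f_i$ is orthogonal to $v$, as required.

The nonnegative function
\[
\gamma\mapsto\Big|\int_X\prod_{i=0}^kf_i\circ\gamma^i\,d\mu-\int_X\prod_{i=0}^k\tilde f_i\,d\mu\Big|
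\]
is the ultralimit of the corresponding functions on the groups $G_j$. By Theorem \ref{thm-mixing}, their averages are at most $Cq_j^{-c}$. Its Loeb integral is therefore zero, and it vanishes almost everywhere.
\end{proof}

\end{document}
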